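# Global stability of Minkowski space for the Einstein–Euler equations with an expanding fluid body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that asymptotically flat initial data for the Einstein–Euler equations have a future geodesically complete development if the metric is nearly flat and the fluid is a dilute, compactly supported, expanding body. No symmetry is assumed. The fluid velocity may be large, rotational and close to the speed of light. The theorem covers ideal gases with variable entropy and polytropes, for every adiabatic exponent $\gamma>1$, as well as dust. The density decays exactly like $t^{-3}$. The starting point is the LeFloch–Ukai symmetrization of the relativistic Euler equations at vacuum.

## 1. Introduction

We study
$$\mathrm{Ric}(g)-\tfrac12R(g)g=T,\qquad T=(\rho+p)\,u\otimes u+p\,g,\qquad g(u,u)=-1,\tag{1}$$
for a fluid body surrounded by vacuum.

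### Previous results

For such bodies, the Cauchy theory without symmetry has been local in time. LeFloch and Ukai [LU] proved local existence on Minkowski space, extending [MUK]. With gravity, local existence is due to Rendall [R] and Brauer–Karp [BK]. In [BK] the Sobolev index satisfies $\frac32<s<\frac2{\gamma-1}+\frac12$, unless $\frac2{\gamma-1}$ is an integer.

Apart from special solutions, such as stationary stars and spherical dust clouds, global results are known in four neighbouring settings.

* **Newtonian gases.** Serre [S] and Grassin [G] showed that expansion gives global smooth solutions. Newtonian gravity is included in [HJ, BDDN].
* **Relativistic gases without gravity.** Disconzi, Hu and Luo [DHL] constructed global expanding solutions with a physical vacuum boundary, in spherical symmetry and for $1<\gamma\le5/3$.
* **Cosmological spacetimes.** Future stability results for (1) include [RS, HS, FOW, BFW]. These spacetimes are not asymptotically flat.
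* **Other matter models.** Minkowski space is stable in vacuum [CK, LR1, LR2], for Klein–Gordon fields [LM, IP] and for Vlasov matter [LT, FJS]. The Vlasov theorems require regular distribution functions and do not cover dust.

To my knowledge, Theorem 1 is the first global existence theorem for the asymptotically flat Einstein–Euler Cauchy problem with nonzero matter and no symmetry, even in the case of dust.

### The fluids

Fix $\gamma>1$. Let $n$ be the particle density and $s$ the entropy. For each model we define a variable $w$ and coefficients $c(w)$, $a(w,s)$.

**(I) Ideal gas:** $p=e^sn^\gamma$ and $\rho=n+p/(\gamma-1)$. Put
$$w=p^{\frac{\gamma-1}{2\gamma}},\qquad c=\tfrac{\gamma-1}2w,\qquad a=\tfrac{(\gamma-1)^2}{4\gamma}\Big(e^{-s/\gamma}+\tfrac{\gamma}{\gamma-1}w^2\Big).$$
Then $p=ne^{s/\gamma}w^2$.

**(II) Polytrope:** $p=K_0\rho^\gamma$ and $s=0$. As in [LU], put $c=\sqrt{p'(\rho)}$ and $w=\int_0^\rho c\,(\rho+p)^{-1}d\rho$. Put $a=1$. Then
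$$c=\sqrt\gamma\,\tan\tfrac{(\gamma-1)w}{2\sqrt\gamma},\qquad \rho=n(1+c^2/\gamma)^{\frac1{\gamma-1}},\qquad p=\rho c^2/\gamma .$$

**(III) Dust:** $p=0$ and $\rho=n$. Put $w=0$, and take $a,c$ from (I).

In each case the Euler equations become
$$\begin{gathered}\nabla_uw+c\operatorname{div}u=0,\qquad a\nabla_uu+c\,\Pi\nabla w=0,\\ \nabla_us=0,\qquad \nabla_un+n\operatorname{div}u=0,\end{gathered}\tag{2}$$
where $\Pi$ is the projection orthogonal to $u$. Moreover $\rho=n\hat\rho(w,s)$ and $p=n\hat p(w,s)$. The functions $a,c,\hat\rho,\hat p$ are smooth near $w=0$, with
$$a>0,\qquad c(0)=0,\qquad c'(0)=\tfrac{\gamma-1}2,\qquad \hat\rho(0,s)=1,\qquad \hat p(0,s)=0 .$$
Finally, the equation of state gives
$$w=f_0(n^{(\gamma-1)/2},s),\qquad f_0\text{ smooth},\quad f_0(0,s)=0.\tag{3}$$
We treat $n$ and $w$ as independent unknowns. System (2) preserves (3), because both sides of (3) solve the same ODE along each flow line.

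### Statement of the results

**Definition.** A smooth map $\bar v:\Omega\to\{|v|<1\}$ on a bounded open set $\Omega\subset\mathbb R^3$ is *dispersive* if

* $\Phi_t(y)=y+t\bar v(y)$ is injective for every $t\ge0$, and
* the Jacobian matrix $\bar v'(y)$ has no eigenvalue in $(-\infty,0]$, for every $y\in\Omega$.

Both conditions hold if $\Omega$ is convex and the symmetric part of $\bar v'$ is positive definite. The definition also allows disconnected $\Omega$, and hence several bodies.

Fix a smooth function $\zeta$ with $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[\frac34,\infty)$. Fix $0<\kappa\le\frac14$ and a compact set $\mathcal K\subset\Omega$. *Admissible data* are smooth solutions $(\bar g,\bar k,n_0,w_0,s_0,V_0)$ of the constraint equations on $\mathbb R^3$ with the following properties.

* The functions $n_0\ge0$ and $w_0$ are supported in $\mathcal K$ and satisfy (3). The entropy $s_0$ and the velocity $V_0$ relative to the unit normal are defined on $\Omega$.
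* As in [LR2], $\bar g_{ij}=(1+\zeta(r)M/r)\delta_{ij}+\bar\phi_{ij}$, where $\bar\phi\to0$ at infinity. For every $k$,
$$\mathcal N_k=\sum_{|\alpha|\le k}\big\|(1+r)^{\frac12+\kappa+|\alpha|}\partial^\alpha(\partial\bar\phi,\bar k)\big\|_{L^2}<\infty .$$

Let $m$ be the Minkowski metric. Put
$$h^0_{\mu\nu}=\zeta\Big(\frac r{1+t}\Big)\frac Mr\,\delta_{\mu\nu},\qquad \delta=\frac\kappa4,\qquad \beta=\min\Big(\frac14,\frac{\gamma-1}2\Big).$$

**Theorem 1.** *Fix one of the fluids (I)–(III), a dispersive field $\bar v$, the set $\mathcal K$, the exponent $\kappa$, an integer $N\ge8$ and $S_0>0$. There are $\varepsilon_0,C>0$ with the following property. Suppose that admissible data satisfy $\|s_0\|_{H^N(\Omega)}\le S_0$ and*
$$|M|+\mathcal N_N+\|n_0\|_{H^{N-1}}+\|w_0\|_{H^N}+\|V_0-\bar v\|_{H^N(\Omega)}\le\varepsilon\le\varepsilon_0 .$$
*Then (1) has a smooth solution with these data on $[0,\infty)\times\mathbb R^3$, in wave coordinates, such that:*

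**(a)** *The spacetime is future causally geodesically complete.*

**(b)** *The energy (9) of $g-m-h^0$ satisfies $E_N(t)\le C\varepsilon^2(1+t)^{C\varepsilon}$, and*
$$|g-m|\le C\varepsilon(1+t+r)^{-1+\delta}(1+|t-r|)^{1/2}.$$

**(c)** *The matter is carried by the flow lines starting in $\mathcal K$. The line starting at $y_0$ has the form $x=\Phi_t(y(t))$, where $y(t)$ converges and $|y(t)-y_0|\le C\varepsilon$. Along it, with $v^i=u^i/u^0$,*
$$|v-\bar v(y(t))|\le C\varepsilon(1+t)^{-\beta},\qquad C^{-1}n_0(y_0)\le(1+t)^3\rho\le Cn_0(y_0).$$

**(d)** *The rescaled density $(1+t)^3\rho(t,\Phi_t(\cdot))$ converges in $H^{N-2}(\Omega)$ as $t\to\infty$.*

The variables $u,w,s$ are constructed on a neighbourhood of the support of the matter. The assumed decay of $\bar k$ means that we work in the centre-of-momentum frame. The next result supplies data.

**Proposition 2.** *Let $n_*\ge0$ be nonzero and supported in $\mathcal K$, with $n_*$ and $n_*^{(\gamma-1)/2}$ smooth. Assume $\int n_*\bar v\,(1-|\bar v|^2)^{-1}dy=0$. Let $s_0$ be smooth with $\|s_0\|_{H^N(\Omega)}\le S_0$. For every small $\lambda>0$ there are data satisfying the hypotheses of Theorem 1 with $n_0=\lambda n_*$ and $V_0=\bar v+b_\lambda$, where $b_\lambda\in\mathbb R^3$ tends to $0$ with $\lambda$.*

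As in [LU, R], the function $w$ is smooth across the edge of the body. Physical vacuum boundaries, where $w^2$ vanishes linearly, are not covered.

### Method

LeFloch and Ukai pair $w$ with the rapidity and the direction of the velocity, which are polar coordinates on the unit hyperboloid. They obtain a symmetric system that is regular at vacuum and whose acoustic coupling carries the factor $c(w)$. They then boost by one reference velocity.

We use the same structure in a regular chart of the hyperboloid, with a whole field of reference velocities $\bar v$. Expansion then becomes damping, as in [S, G], and the acoustic terms become quadratic errors.

The density has one derivative fewer than the Einstein equations appear to need. We recover it from the better regularity of its material derivative. This idea is familiar for dust [HS], and here it removes all restrictions on $\gamma$. A separate transport equation for the density also appears in [BK].

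The metric estimates follow the scheme of Lindblad and Rodnianski [LR2], with Lie derivatives as in [LT]. We prove them here, since the published theorems do not cover our source term.

## 2. The equations

### Symmetric form

Put $D=\partial_t+v^i\partial_i$, so that $u=u^0D$ with $u^0$ a smooth function of $(g,v)$. The vectors
$$e_j=\frac{\partial u}{\partial v^j}=u^0(l_jD+\partial_j),\qquad l_j=\frac{\partial\log u^0}{\partial v^j},$$
form a basis of $u^\perp$. We have $\nabla_\mu u=e_j\partial_\mu v^j+O(\partial g)$. Here $O(\partial g)$ denotes an expression linear in $\partial g$ with smooth coefficients. In particular,
$$(u^0)^{-1}\operatorname{div}u=\partial_jv^j+l_jDv^j+O(\partial g).\tag{4}$$
Contract the second equation of (2) with $e_i$, and divide the first two equations by $u^0$. This gives
$$A\,D\binom wv+c(w)\binom{\partial_jv^j}{\nabla_xw}=O(\partial g),\qquad A=\begin{pmatrix}1&c\,l_j\\c\,l_i&a\,g(e_i,e_j)\end{pmatrix}.\tag{5}$$
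The matrix $A$ is symmetric. At $w=0$ it is block diagonal and positive definite.

### Expanding coordinates

Use the coordinates $\sigma=\log(1+t)$ and $y=\Phi_t^{-1}(x)$. Then
$$(1+t)\partial_{x^i}=\mathcal J_i^j\partial_{y^j},\qquad \mathcal J=\big(e^{-\sigma}\mathrm{Id}+(1-e^{-\sigma})\bar v'\big)^{-1}.$$
By the eigenvalue condition, $\mathcal J$ is smooth in $(e^{-\sigma},y)\in[0,1]\times\Omega$. Put
$$z=v-\bar v(y),\qquad U=(w,z),\qquad \xi=\mathcal Jz,\qquad \Gamma=(1+t)\partial g .$$
With $Q=(\bar v'-\mathrm{Id})\mathcal J$ we have $\bar v'\mathcal J=\mathrm{Id}+e^{-\sigma}Q$. Hence
$$\mathcal D:=(1+t)D=\partial_\sigma+\xi\cdot\partial_y,\qquad \mathcal Dv=\mathcal Dz+z+e^{-\sigma}Qz,$$
and $(1+t)\partial_{x^j}\bar v^j=3+e^{-\sigma}\operatorname{tr}Q$.

Multiplying (5) by $(1+t)A^{-1}$ gives the following system, with $\chi=1$:
$$\partial_\sigma U+\Lambda U+\chi B^j\partial_{y^j}U=\chi\big(e^{-\sigma}R_1U+R_2(U,U)+R_3\Gamma\big).\tag{6}$$
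Here $\Lambda=\operatorname{diag}(\frac32(\gamma-1),1,1,1)$, the matrices $AB^j$ are symmetric, and $B^j=R_4^jU$. The $R_i$ are smooth functions of $(e^{-\sigma},y,g,s,U)$.

We now localize. Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near $\mathcal K$. We solve (6) with this $\chi(y)$, together with the equations for $s$ and $n$ in (2). The data for $z$ and $s$ are multiplied by $\chi$. Then $U,s,n$ remain supported in $\{y\in\operatorname{supp}\chi\}$. Section 5 shows that the matter never leaves the interior of $\{\chi=1\}$.

Fix a second cutoff $\chi_1$ equal to $1$ near $\operatorname{supp}\chi$, and a smooth open set $\Omega'\Subset\Omega$ containing its support. The *tube* $\{y\in\Omega'\}$ lies in a region $\{r\le R+v_*t\}$, where $R\ge1$ and $\max(\frac34,\sup_{\Omega'}|\bar v|)<v_*<1$. When needed, we extend $D$ to all of space as $\partial_t+\chi_1v^i\partial_i$. This does not change $D$ near the support of $n$.

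### The metric

Write $g=m+h$, $h=h^0+\phi$, $H=g^{-1}-m^{-1}$ and $\Box_g=g^{\alpha\beta}\partial_\alpha\partial_\beta$. Indices on $h$, $\phi$ and $H$ are moved with $m$, so $H=-h+O(h^2)$. The reduced Einstein equations are
$$\Box_gh=F(h)(\partial h,\partial h)-2\hat T,\qquad \hat T=T-\tfrac12g\operatorname{tr}_gT=n\,\Theta(g,v,w,s),\tag{7}$$
with $\Theta$ smooth. The wave coordinate condition has the form
$$\mathcal Gh=O(h)\partial h,\qquad (\mathcal G\pi)_\mu:=\partial^\alpha\pi_{\alpha\mu}-\tfrac12\partial_\mu\operatorname{tr}_m\pi .\tag{8}$$

We use two standard facts [LR1, LR2].

1. If the constraints and (8) hold initially and $\operatorname{div}_gT=0$, then (7) propagates (8), and (1) holds.
2. Under (8), $F$ is the sum of cubic terms $O(h)\partial h\partial h$ and a Lorentz-invariant quadratic expression $F^{(2)}$. Up to a linear combination of classical null forms, $F^{(2)}_{\mu\nu}$ is a constant multiple of $P(\partial_\mu h,\partial_\nu h)$, where
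$$P(\pi,\pi')=\tfrac14\operatorname{tr}\pi\operatorname{tr}\pi'-\tfrac12\pi^{\alpha\beta}\pi'_{\alpha\beta}.$$

At $t=0$ take $g_{ij}=\bar g_{ij}$, $g_{0i}=0$, $g_{00}=-1+\zeta M/r$, $\partial_tg_{ij}=-2\sqrt{-g_{00}}\,\bar k_{ij}$ and $v=\sqrt{-g_{00}}\,V_0$. Determine $\partial_tg_{0\mu}$ from (8).

Direct computation shows that $\Box h^0$ and $\mathcal Gh^0$ vanish for $r\ge\frac34(1+t)$.

## 3. Recovering a derivative, and local existence

Unmarked norms are $L^2(\mathbb R^3,dx)$ norms.

**Lemma 3.** *Consider a slab $[t_0,t_1]\times\mathbb R^3$ with $t_1-t_0\le1$. Let $D=\partial_t+v^i\partial_i$ with $|v|\le v_*<1$, and let $g$ be sufficiently close to $m$ in $C^0$. Let $Z$ be a vector field, and suppose*
$$\Box_g\psi=Zf+f',$$
*where $f$ has compact support in $x$. Then*
$$\sup_t\|\partial\psi\|\le C\Big(\|\partial\psi(t_0)\|+\|f(t_0)\|+\int_{t_0}^{t_1}(\|Df\|+\|f'\|)\,dt\Big).$$
*The constant depends on $v_*$ and on $C^1$ bounds for $g,D,Z$ on the supports of $\psi$ and $f$. If the slab is short in terms of those bounds, it depends only on $v_*$ and the $C^0$ bounds.*

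*Proof.* The field $D$ is uniformly timelike. The energy identity with multiplier $D\psi$ gives
$$\|\partial\psi(t)\|^2\lesssim\|\partial\psi(t_0)\|^2+C\int_{t_0}^t\|\partial\psi\|^2+\Big|\int_{t_0}^t\!\!\int(Zf+f')D\psi\Big|.$$
The tensor $X^{\alpha\beta}=Z^\alpha D^\beta-D^\alpha Z^\beta$ is antisymmetric. Therefore
$$Zf\,D\psi=Df\,Z\psi+\partial_\alpha(fX^{\alpha\beta}\partial_\beta\psi)-f\,\partial_\alpha X^{\alpha\beta}\,\partial_\beta\psi .$$
So the last integral in the energy inequality is
$$\lesssim\sup\|\partial\psi\|\Big(\sup\|f\|+\int(\|Df\|+C\|f\|+\|f'\|)\Big).$$
The transport estimate gives $\sup\|f\|\le e^{C(t_1-t_0)}(\|f(t_0)\|+\int\|Df\|)$. Gronwall's inequality finishes the proof. ∎

**Lemma 4.** *The localized system has a unique smooth local solution. With $W=(U,s)$, it continues as long as $|h|+|U|$ stays below a fixed small constant and*
$$\mathcal X_N=\|\partial\phi\|_{H^N}+\|W\|_{H^N}+\|n\|_{H^{N-1}}$$
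*stays bounded. On compact time intervals of existence, $(1+r)^{1/2+\kappa+|\alpha|}\partial\partial^\alpha\phi$ is continuous in $L^2$ for every $\alpha$.*

*Proof.* Fix $k\ge N$. On a short interval of length $t_1$, consider pairs $(\tilde\phi,\tilde W)$ with the given data and the support property above, such that
$$\|\partial\tilde\phi\|_{H^k}+\|\tilde W\|_{H^k}\le A_1,\qquad\|\partial_t\tilde W\|_{H^{k-1}}\le A_2 .$$
Insert such a pair in all coefficients and right-hand sides, leaving $n$ as an unknown. Solve the linear transport equation for $n$, the linear symmetric hyperbolic system for $W$, and then the linear wave equation for $\phi$.

The usual Sobolev estimates handle every term except $k$ derivatives of the source $n\tilde\Theta$. By (4), $\tilde Dn=\tilde\vartheta n$, where $\tilde\vartheta$ is affine in $(\partial\tilde g,\partial\tilde W)$. Thus $n$ and $\tilde D(n\tilde\Theta)$ are bounded in $H^{k-1}$ in terms of $A_1,A_2$. For $|\alpha|=k-1$, the function $f=\partial_x^\alpha(n\tilde\Theta)$ therefore satisfies $\|\tilde Df\|\le C(A_1,A_2)$.

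Lemma 3 with $Z=\partial_j$ bounds the contribution of $\partial_jf$ by $C_0\|f(0)\|+t_1C(A_1,A_2)$, with $C_0$ independent of $A_1,A_2$. Choose $A_1$ large, then $A_2$ from the equation for $\partial_tW$, and then $t_1$ small. The iteration now preserves the bounds.

For differences of iterates, denoted by $\triangle$, use the same estimates with $k=1$. Put
$$\mathsf d_1=\sup_t(\|\partial\triangle\phi\|_{H^1}+\|\triangle W\|_{H^1}),\qquad \mathsf d_0=\sup_t\|\partial_t\triangle W\| .$$
The difference of the sources $n\tilde\Theta$ vanishes initially, and its material derivative is $O(\tilde{\mathsf d}_1+\tilde{\mathsf d}_0)$ in $L^2$. Hence
$$\mathsf d_1\le Ct_1(\tilde{\mathsf d}_1+\tilde{\mathsf d}_0),\qquad \mathsf d_0\le C(\mathsf d_1+\tilde{\mathsf d}_1).$$
The iteration is thus a contraction for $\mathsf d_1+\sqrt{t_1}\,\mathsf d_0$. This proves existence and uniqueness.

For $k>N$, the Moser inequalities make the same estimates linear in $\mathcal X_k$, with constants depending on $\mathcal X_{k-1}$. Induction on $k$ gives smoothness and the continuation criterion.

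On a bounded time interval, (7) is the vacuum system outside a fixed ball. Weighted regularity there follows from the usual energy estimate with polynomial weights, by induction on $|\alpha|$. ∎

## 4. The bootstrap assumption

Put $q=r-t$, $\langle q\rangle=1+|q|$ and $\tau=1+t+r$. Let $L=\partial_t+\partial_r$ and $\partial_q=\frac12(\partial_r-\partial_t)$. Then
$$\partial_\alpha=L_\alpha\partial_q+\bar\partial_\alpha,$$
where the $\bar\partial_\alpha$ are tangent to the cones $q=\mathrm{const}$.

Let $Z$ range over the translations, rotations, boosts and the scaling field $S$. Recall that
$$\tau|\bar\partial f|+\langle q\rangle|\partial f|\lesssim\sum_Z|Zf| .$$

On tensors, let $\mathcal L_Z$ be the Lie derivative if $Z\ne S$, and let $\mathcal L_S=S$ act on components. Write
$$\pi_I=\mathcal L^I\pi,\qquad|\pi|_k=\sum_{|I|\le k}|\pi_I|,\qquad|\partial\pi|_k=\sum_{|I|\le k}|\partial\pi_I|,$$
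and define $|\bar\partial\pi|_k$ similarly. Define
$$\omega=\begin{cases}1+\langle q\rangle^{1+2\kappa},&q\ge0,\\1+\langle q\rangle^{-1/2},&q<0,\end{cases}\qquad\|f\|_\omega^2=\int\omega f^2dx,\qquad E_k=\sum_{|I|\le k}\|\partial\phi_I\|_\omega^2.\tag{9}$$
Note that $0<\omega'\lesssim\omega/\langle q\rangle$.

Expressing time derivatives through the equations gives $E_N(0)\lesssim\varepsilon^2$. This uses only $N-1$ derivatives of $n_0$.

Assume on an interval $[0,t^*)$ that
$$E_N(t)^{1/2}\le\eta(1+t)^\delta,\qquad\varepsilon\le\eta\ll1.\tag{10}$$
Implicit constants below are independent of $\varepsilon$, $\eta$ and $t^*$.

**Weak decay.** Put
$$d=\eta\tau^{-1+\delta}\times\begin{cases}\langle q\rangle^{-1-\delta},&q\ge0,\\\langle q\rangle^{-1/2},&q<0.\end{cases}$$
The Klainerman–Sobolev inequality states that $\tau\langle q\rangle^{1/2}|f|\lesssim\sum_{|I|\le2}\|Z^If\|$. Apply it to $\varpi(q)\partial\phi_I$, where $\varpi\simeq\omega^{1/2}$ is smooth, equals $1$ for $q\le1$, and satisfies $|Z^J\varpi|\lesssim\varpi$. Then integrate in $r$ from infinity. Since $|h^0|_k+\tau|\partial h^0|_k\lesssim\varepsilon/\tau$, we obtain
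$$|\partial h|_{N-2}+\langle q\rangle^{-1}|h|_{N-2}+\tau\langle q\rangle^{-1}|\bar\partial h|_{N-3}\lesssim d,\tag{11}$$
and the same bounds for $\phi$. Directly from the definition of $d$,
$$\frac{\langle q\rangle d}\tau\lesssim\frac\eta\tau,\qquad\langle q\rangle d^2\lesssim\frac{\eta^2}\tau,\qquad\tau d^2\omega\lesssim\eta^2\omega',\qquad\Big\|\frac d\tau\Big\|_\omega^2\lesssim\frac{\eta^2}{1+t}.\tag{12}$$

**Hardy inequality.** Let $0\le\alpha\le2$, and let $\theta(q)>0$ satisfy $\theta'\simeq\theta/\langle q\rangle$. Then
$$\int\tau^{-\alpha}\theta\langle q\rangle^{-1}f^2dx\lesssim\int\tau^{-\alpha}\theta\langle q\rangle|\partial_rf|^2dx.\tag{13}$$
Indeed, $\partial_r(r^2\tau^{-\alpha}\theta)\ge r^2\tau^{-\alpha}\theta'$. Integrate by parts on each ray and use Cauchy–Schwarz. In our applications the boundary term vanishes, because $\phi_I=o(r^{-1-\kappa})$.

Take $\alpha=0$, with $\theta=\langle q\rangle^{2\kappa}$ for $q\ge0$ and $\theta=\langle q\rangle^{-1}$ for $q<0$. This gives
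$$\|Y_k\|_\omega^2\lesssim E_k,\qquad Y_k:=|\partial\phi|_k+\langle q\rangle^{-1}|\phi|_k.\tag{14}$$
We also record that
$$|h|_k+\langle q\rangle|\partial h|_k\lesssim\langle q\rangle Y_k+\varepsilon/\tau.\tag{15}$$

## 5. The fluid estimates

Put
$$\|f\|_{[k]}=\sum_{|\alpha|\le k}\|\partial_{\sigma,y}^\alpha f\|_{L^2(\Omega',dy)} .$$
For $k\ge4$ these norms obey the usual product, commutator and composition estimates.

In the tube we have $\langle q\rangle\simeq\tau\simeq e^\sigma$ and $dx\simeq e^{3\sigma}dy$. There the families $\{Z\}$, $\{(1+t)\partial\}$ and $\{\partial_\sigma,\partial_y\}$ define equivalent norms of each order. Hence (10) and (11) give
$$\|h\|_{[N]}+\|\Gamma\|_{[N]}\lesssim\eta e^{-(1/2-\delta)\sigma}\le\eta e^{-\beta\sigma}.$$

**Lemma 5.** *Let $\nu=n\det(\mathrm{Id}+t\bar v')$. Then*
$$\|U\|_{[N]}\lesssim\eta e^{-\beta\sigma},\qquad\|s\|_{[N]}\lesssim1,\qquad\|\nu\|_{[N-1]}+e^{\beta\sigma}\|\mathcal D\nu\|_{[N-1]}\lesssim\varepsilon .$$

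*Proof.* The equations give, at $\sigma=0$, the bounds $\|U\|_{[N]}+\|\nu\|_{[N-1]}\lesssim\varepsilon$ and $\|s\|_{[N]}\le S_1$, for a fixed $S_1\ge1$. We argue by continuity, assuming $\|U\|_{[N]}\le\eta^{1/2}$ and $\|s\|_{[N]}\le2S_1$.

Apply $\partial^\alpha_{\sigma,y}$ to (6), with $|\alpha|\le N$. The differentiated right-hand side and the commutator $[\partial^\alpha,\chi B^j]\partial_jU$ are bounded in $L^2(dy)$ by
$$C(e^{-\sigma}+\eta^{1/2})\|U\|_{[N]}+C\eta e^{-\beta\sigma}.$$
Let $\mathcal E=\sum_{|\alpha|\le N}\int A\,\partial^\alpha U\cdot\partial^\alpha U\,dy$. The matrix $A$ depends only on $(y,g,s,U)$, and $\partial_\sigma s=-\xi\cdot\partial_ys$. So $\partial_\sigma A$ and $\partial_j(\chi AB^j)$ are $O(\eta^{1/2})$.

At $w=0$ the matrix $A$ commutes with $\Lambda$, and $\Lambda\ge3\beta$. Thus $A\Lambda X\cdot X\ge(3\beta-C\eta^{1/2})AX\cdot X$. For small $\eta$ we obtain
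$$\frac{d\mathcal E}{d\sigma}\le(-4\beta+Ce^{-\sigma})\mathcal E+C\eta e^{-\beta\sigma}\mathcal E^{1/2}.$$
This yields $\|U\|_{[N]}\lesssim\eta e^{-\beta\sigma}$.

Since $\mathcal Ds=0$, the transport estimate gives $\|s\|_{[N]}\le S_1e^{C\eta}$. Both continuity assumptions are therefore improved.

Finally, $(1+t)\partial_{x^j}\bar v^j=\partial_\sigma\log\det(\mathrm{Id}+t\bar v')$. So (4) gives $\mathcal D\nu=\vartheta\nu$, where $\vartheta$ is linear in $(U,\partial_{\sigma,y}U,\Gamma)$ with smooth coefficients. Hence $\|\vartheta\|_{[N-1]}\lesssim\eta e^{-\beta\sigma}$. The transport estimate now gives the bounds for $\nu$. ∎

Flow lines solve $dy/d\sigma=\xi=O(\eta e^{-\beta\sigma})$. Those starting in a fixed small neighbourhood of $\mathcal K$ therefore stay in the interior of $\{\chi=1\}$. On the open set they sweep out, (2) and (3) hold. Also, $n$ vanishes off the flow lines from $\mathcal K$.

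It follows that $\operatorname{div}_gT=0$ on $\{n>0\}$ and in the interior of $\{n=0\}$. By continuity it holds everywhere. **Thus (8) and the Einstein–Euler equations hold on $[0,t^*)$.**

We next estimate the source. Let $\tilde{\mathcal L}_S=S+2$, and $\tilde{\mathcal L}_Z=\mathcal L_Z$ for $Z\neq S$. Put
$$\Sigma_I=\tilde{\mathcal L}^I(-2\hat T-\Box h^0).$$
Since $\hat T=e^{-3\sigma}\nu\,(\det\mathcal J)\Theta$, Lemma 5 gives
$$\|\hat T\|_{[N-1]}+\|\mathcal D\hat T\|_{[N-1]}\lesssim\varepsilon e^{-3\sigma}.$$
Commuting $\mathcal D$ with $N-1$ vector fields produces at most $N-1$ derivatives of $\hat T$ and of $\xi$. Also $|\Box h^0|_N\lesssim\varepsilon\tau^{-3}$. Consequently, for $|I|\le N$, each component of $\Sigma_I$ can be written as
$$Zf+f',\qquad\|f\|+(1+t)\|Df\|+\|f'\|\lesssim\varepsilon(1+t)^{-3/2},\tag{16}$$
with $f,f'$ supported in $\{r\le R+v_*t\}$. Note that (16) contains $\varepsilon$, and not the bootstrap constant $\eta$.

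## 6. Sharp decay for the metric

For a symmetric tensor $\pi$, put
$$|\pi|_{LL}=|\pi_{\alpha\beta}L^\alpha L^\beta|,\qquad|\pi|_{\mathcal T}=\sup\{|\pi(X,X')|:\ |X|=|X'|=1,\ L_\alpha X^\alpha=0\},$$
where $|X|$ is the Euclidean length. These seminorms depend only on $x/r$. For $\partial\pi$, sum them over the four tensors $\partial_\alpha\pi$.

Any $\pi$ can be written as
$$\pi_{\mu\nu}=O(|\pi|)L_\mu L_\nu+O(|\pi|_{\mathcal T}).\tag{17}$$
Since $P(L\otimes L,\pi')=-\frac12\pi'_{LL}$, this implies
$$|P(\pi,\pi')|\lesssim|\pi|_{\mathcal T}|\pi'|+|\pi||\pi'|_{LL}.\tag{18}$$
Substituting $\partial_\alpha=L_\alpha\partial_q+\bar\partial_\alpha$ gives three further relations:
$$F^{(2)}_{\mu\nu}(\partial\pi,\partial\pi')=\mathrm{const}\cdot L_\mu L_\nu P(\partial_q\pi,\partial_q\pi')+O(|\bar\partial\pi||\partial\pi'|+|\partial\pi||\bar\partial\pi'|),\tag{19}$$
$$\pi^{\alpha\beta}\partial_\alpha\partial_\beta f=\pi_{LL}\partial_q^2f+O(|\pi||\bar\partial\partial f|),\tag{20}$$
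$$|\partial\pi|_{LL}\lesssim|\bar\partial\pi|+|\mathcal G\pi|.\tag{21}$$
In (19), $F^{(2)}$ is polarized. To get (21), contract $\mathcal G\pi$ with $L$.

Lorentz invariance and homogeneity give
$$\Box_g\pi_I=\tilde{\mathcal L}^I\Box_g\pi-\sum_{J+K=I,\ |J|\ge1}H_J^{\alpha\beta}\partial_\alpha\partial_\beta\pi_K,\tag{22}$$
where the sum runs over the splittings in the Leibniz rule. Likewise,
$$\tilde{\mathcal L}^IF^{(2)}(\partial h,\partial h)=\sum_{J+K=I}F^{(2)}(\partial h_J,\partial h_K),\qquad|\mathcal G\pi_I|\lesssim|\mathcal G\pi|_{|I|}.$$

**The gauge components.** For $|J|\le N-3$, (8), (11) and (21) give
$$|\partial h_J|_{LL}\lesssim\langle q\rangle d/\tau+\langle q\rangle d^2 .$$
Integrate in $r$ from infinity. For $q\ge0$ use $\int_0^\infty(\tau+x)^{-2+\delta}x^{-\delta}dx=C/\tau$. Since $H=-h+O(h^2)$, we obtain
$$|H_J|_{LL}\lesssim\frac\eta\tau+\eta\tau^{-2+2\delta}\langle q\rangle^{3/2}\mathbf 1_{q<0}\lesssim\frac{\eta\langle q\rangle}\tau,\qquad|\partial H|_{LL}+|\bar\partial H|\lesssim\frac\eta\tau.\tag{23}$$

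**Lemma 6.** *We have $|\partial h|_{\mathcal T}\lesssim\eta(1+t)^{-1}$. For $|I|\le N-4$ we have $|\partial h_I|_{\mathcal T}\lesssim\eta(1+t)^{-1+C\eta}$.*

*Proof.* Let $\mathcal W=\{t\ge t_*,\ |q|\le t^{1/4}\}$. Fix $t_*$ so large that $\mathcal W$ misses the tube and $r\ge t/2$ in $\mathcal W$. Outside $\mathcal W$ and on its boundary, $d\lesssim\eta/(1+t)$, so (11) suffices.

In $\mathcal W$, (11) and (23) give $|h|_{N-2}\lesssim\eta t^{-3/4}$ and $|H_J|_{LL}\lesssim\eta/t$. Thus (19), (20) and (22) imply
$$\Big|\Box_gh_I+\sum_{J+K=I,\ |J|\ge1}(H_J)_{LL}\partial_q^2h_K\Big|_{\mathcal T}\lesssim\eta t^{-9/4}.$$
Here we used $|L\otimes L|_{\mathcal T}=0$.

Put $\Psi_I=\partial_q(rh_I)$, and use $r\Box f=2L\partial_q(rf)+r^{-1}\Delta_{S^2}f$ together with (20). We get
$$\big|(2L+H_{LL}\partial_q)\Psi_I\big|_{\mathcal T}\lesssim\eta t^{-5/4}+\mathbf 1_{|I|\ge1}\,\eta\sum_{|K|\le|I|}|\partial h_K|_{\mathcal T}.$$
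Also $r\partial_\alpha h_I=L_\alpha\Psi_I+O(\eta)$ in $\mathcal W$.

The field $2L+H_{LL}\partial_q$ preserves $x/r$, and its time component is at least $1$. Integrate backwards along it to $\partial\mathcal W$, where $\Psi_I=O(\eta)$. For $|I|=0$ this proves the first claim. In general, the function
$$\mathcal A(t)=(1+t)\sup_x\sum_{|I|\le N-4}|\partial h_I|_{\mathcal T}$$
satisfies $\mathcal A(t)\lesssim\eta+\eta\int_0^t\mathcal A(t')(1+t')^{-1}dt'$. Gronwall's inequality proves the second claim. ∎

## 7. Energy estimates and global existence

Put
$$[\![f]\!]_t^2=\sup_{t'\le t}\|\partial f(t')\|_\omega^2+\int_0^t\!\!\int\omega'|\bar\partial f|^2dx\,dt' .$$

**Lemma 7.** *We have*
$$[\![f]\!]_t^2\lesssim\|\partial f(0)\|_\omega^2+\int_0^t\Big(\frac{\eta\|\partial f\|_\omega^2}{1+t'}+\frac{1+t'}\eta\|\Box_gf\|_\omega^2\Big)dt'.$$
*The same estimate holds from any later initial time.*

*Proof.* Let $X^\alpha=g^{\alpha\beta}\partial_\beta f\,\partial_tf-\frac12\delta_0^\alpha g^{\mu\nu}\partial_\mu f\partial_\nu f$. Then $-X^0\simeq|\partial f|^2$, and
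$$\partial_\alpha X^\alpha=\Box_gf\,\partial_tf+\partial_\alpha H^{\alpha\beta}\partial_\beta f\,\partial_tf-\tfrac12\partial_tH^{\mu\nu}\partial_\mu f\partial_\nu f,$$
$$L_\alpha X^\alpha=\tfrac12\big((Lf)^2+|\nabla_xf|^2-(\partial_rf)^2\big)+O\big(|H|_{LL}|\partial f|^2+|H||\bar\partial f||\partial f|\big).$$
The first term of $L_\alpha X^\alpha$ is comparable to $|\bar\partial f|^2$. Integrate $\partial_\alpha(\omega X^\alpha)=\omega\partial_\alpha X^\alpha+\omega'L_\alpha X^\alpha$. By (11), (12) and (23), the terms containing $H$ are bounded by
$$C\omega\big(\eta\tau^{-1}|\partial f|^2+d|\bar\partial f||\partial f|\big)\lesssim\eta\tau^{-1}\omega|\partial f|^2+\eta\,\omega'|\bar\partial f|^2 .$$
Absorb the last term, and apply Young's inequality to $\omega\,\Box_gf\,\partial_tf$. ∎

By (7) and (22), we may write $\Box_g\phi_I=\Sigma_I+F_I$, where
$$F_I=\tilde{\mathcal L}^I\big(F-H^{\alpha\beta}\partial_\alpha\partial_\beta h^0\big)-\sum_{J+K=I,\ |J|\ge1}H_J^{\alpha\beta}\partial_\alpha\partial_\beta\phi_K .$$
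We treat the two parts separately.

**Lemma 8.** *Let $|I|\le N$, and let $\Box_g\psi_I=\Sigma_I$ with zero data. Then $[\![\psi_I]\!]_t\lesssim\varepsilon(1+t)^{C\eta}$.*

*Proof.* Let $t_j=2^j-1$. Write $\psi_I=\sum_{j\ge0}\psi^j$, where $\psi^j$ is the forward solution with source $\mathbf 1_{[t_j,t_{j+1}]}\Sigma_I$.

The propagation speed is at most $1+C\eta$. Thus, for $t\in[t_j,t_{j+1}]$ and small $\eta$, the support of $\psi^j$ lies in
$$\{q\le R+1-(1-v_*)2^{j-1}\}.$$
There $\omega\simeq1$ and $\langle q\rangle\simeq2^j$. After rescaling the coordinates by $2^j$, the coefficients of $g$, $2^jD$ and $Z$ are bounded in $C^1$ on this set, uniformly in $j$. Lemma 3 and (16) give
$$\sup_{[t_j,t_{j+1}]}\|\partial\psi^j\|\lesssim2^j\sup_{[t_j,t_{j+1}]}\big(\|f\|+2^j\|Df\|+\|f'\|\big)\lesssim\varepsilon2^{-j/2}.$$
Since $\omega'\lesssim2^{-j}$ on this set, $[\![\psi^j]\!]_{t}\lesssim\varepsilon2^{-j/2}$ for $t\le t_{j+1}$.

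After time $t_{j+1}$ the equation for $\psi^j$ is homogeneous. Lemma 7 and Gronwall's inequality then give $[\![\psi^j]\!]_t\lesssim\varepsilon2^{-j/2}(1+t)^{C\eta}$. Sum over $j$. ∎

**Lemma 9.** *For $|I|\le k\le N$, and with $E_{-1}=0$,*
$$(1+t)\|F_I\|_\omega^2\lesssim\eta^2\Big(\frac{E_k+\varepsilon^2}{1+t}+\frac{E_{k-1}}{(1+t)^{1-C\eta}}+\int\omega'|\bar\partial\phi|_k^2dx\Big).$$

*Proof.* Call a term *harmless* if it is $O(\eta(1+t)^{-1}Y_k+\varepsilon\tau^{-3/2}d)$. By (12) and (14), harmless terms obey the required bound. By (12) and (15), the expression
$$(d^2+d/\tau)\big(|h|_k+\langle q\rangle|\partial h|_k\big)$$
is harmless.

In each product, at most one factor carries more than $N/2$ vector fields. The other factors obey (11). The cubic terms are therefore harmless. So are the terms from $H\partial^2h^0$, because $\varepsilon\tau^{-2}\lesssim d$.

*Quadratic terms.* Consider $F^{(2)}(\partial h_J,\partial h_K)$ with $|J|\le|K|$. Then $|J|\le N/2\le N-4$. By (11), (18) and (19), up to harmless terms it is bounded by
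$$|\partial h_J|_{\mathcal T}|\partial\phi_K|+d\big(|\partial\phi_K|_{LL}+|\bar\partial\phi_K|\big).$$
By Lemma 6, the first term is harmless if $|J|=0$. Otherwise it is $O(\eta(1+t)^{-1+C\eta}|\partial\phi|_{k-1})$, which is allowed.

*Commutator terms.* By (20),
$$|H_J^{\alpha\beta}\partial_\alpha\partial_\beta\phi_K|\lesssim\big(\langle q\rangle^{-1}|H_J|_{LL}+\tau^{-1}|H_J|\big)|\partial\phi|_{|K|+1},\qquad|K|+1\le k .$$
If $|J|\le N/2$, this is harmless by (11) and (23). Otherwise $|\partial\phi|_{|K|+1}\lesssim\min(d,Y_k)$, and
$$|H_J|_{LL}\lesssim|\phi_J|_{LL}+\varepsilon/\tau+\langle q\rangle d\,|h|_k .$$
The only contribution that is not harmless is $d\langle q\rangle^{-1}|\phi_J|_{LL}$.

*The remaining terms.* It remains to bound, for $|J|\le k$,
$$\int\tau d^2\omega\Big(|\bar\partial\phi_J|^2+|\partial\phi_J|_{LL}^2+\langle q\rangle^{-2}|\phi_J|_{LL}^2\Big)dx.\tag{24}$$
For the last term apply (13) with $\alpha=1-2\delta$, taking $\theta=\langle q\rangle^\kappa$ for $q\ge0$ and $\theta=\langle q\rangle^{-2}$ for $q<0$. These weights satisfy
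$$\tau d^2\omega\langle q\rangle^{-2}\lesssim\eta^2\tau^{-\alpha}\theta\langle q\rangle^{-1},\qquad\tau^{-\alpha}\theta\langle q\rangle\lesssim\omega' .$$
Since $\partial_rL^\mu=0$, this and (12) bound (24) by
$$C\eta^2\int\omega'\big(|\bar\partial\phi_J|^2+|\partial\phi_J|_{LL}^2\big)dx .$$
Finally, (8), (15), (21) and the support of $\mathcal Gh^0$ give
$$|\partial\phi_J|_{LL}\lesssim|\bar\partial\phi_J|+\langle q\rangle d\,Y_k+\varepsilon d/\tau+\varepsilon\tau^{-2}\mathbf 1_{r\le3(1+t)/4}.$$
By (12) and (14), the last three terms contribute at most $C(E_k+\varepsilon^2)/(1+t)$ to $\int\omega'|\partial\phi_J|_{LL}^2dx$. ∎

### Proof of Theorem 1, except (a)

Let $\mathbf E_k(t)=\sum_{|I|\le k}[\![\phi_I]\!]_t^2$. Apply Lemma 7 to $\phi_I-\psi_I$, and use Lemmas 8 and 9. This gives
$$\mathbf E_k(t)\lesssim\varepsilon^2(1+t)^{C\eta}+\eta\,\mathbf E_k(t)+\eta\int_0^t\Big(\frac{\mathbf E_k}{1+t'}+\frac{\mathbf E_{k-1}}{(1+t')^{1-C\eta}}\Big)dt'.$$
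Absorb the term $\eta\mathbf E_k(t)$. Gronwall's inequality and induction on $k$ yield
$$E_N(t)^{1/2}\le C_*\varepsilon(1+t)^{C_*\eta},$$
with $C_*\ge1$ independent of $\varepsilon$, $\eta$ and $t^*$.

Choose $\eta=2C_*\varepsilon$. Take $\varepsilon_0$ so small that $C_*\eta\le\delta$ and all earlier smallness conditions on $\eta$ hold. Then (10) improves by a factor of two. By continuity and Lemmas 4 and 5, the solution is global. Together with (11), this proves (b).

Along a flow line, $dy/d\sigma$ and $z$ are $O(\varepsilon e^{-\beta\sigma})$, and $d\nu/d\sigma=O(\varepsilon e^{-\beta\sigma})\nu$. Since
$$(1+t)^3\rho=\nu\,(\det\mathcal J)\,\hat\rho(w,s),$$
statement (c) follows.

Moreover $\partial_\sigma\nu=\mathcal D\nu-\xi\cdot\partial_y\nu$ is integrable in $\sigma$ with values in $H^{N-2}$. As $\sigma\to\infty$, we have $\mathcal J\to(\bar v')^{-1}$ and $\hat\rho\to1$ in $H^N(\Omega')$. This proves (d). ∎

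## 8. Geodesic completeness

Let $p^\alpha$ be the tangent of an affinely parametrized future causal geodesic. Since $h$ is small, $|p|\simeq p^0\simeq|p_0|$, where $p_0=g_{0\alpha}p^\alpha$.

Let a dot denote $d/dt$ along the geodesic. The geodesic equation gives $\dot p_0=\partial_th(p,p)/(2p^0)$, and $L_\alpha p^\alpha=p^0\dot q$. By (17) and Lemma 6,
$$\Big|\frac{\dot p_0}{p_0}\Big|\lesssim\frac\varepsilon{1+t}+d\,\dot q^2 .$$
At $r=0$ this bound follows directly from (11).

Causality gives $\dot q\le C|h|$. Hence $\dot q^2\lesssim|\dot q|\le-\dot q+2C|h|$. Also $d\lesssim\varepsilon(1+t)^{-1/4}\langle q\rangle^{-9/8}$. The function $\Xi(q)=\int_{-\infty}^q\langle q'\rangle^{-9/8}dq'$ is bounded. Using (b), we find
$$\int d\,\dot q^2\,dt\lesssim-\varepsilon\int(1+t)^{-1/4}\,\frac{d}{dt}\Xi(q)\,dt+C\varepsilon\int(1+t)^{-5/4+\delta}dt\lesssim\varepsilon,$$
after an integration by parts in the first integral.

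Thus $p^0\le C'(1+t)^{C\varepsilon}$, with $C'$ depending on the geodesic. The geodesic therefore extends to $t=\infty$. Its affine length $\int dt/p^0$ is infinite when $C\varepsilon\le1$. This proves (a) and completes the proof of Theorem 1. ∎

## 9. Proof of Proposition 2

We use the conformal method. Take $\bar g_{ij}=\psi^4\delta_{ij}$ and $\bar k=\psi^{-2}K$, with $K$ trace-free. Introduce a second parameter $\lambda'$, and put
$$n_0=\lambda n_*,\qquad w_0=f_0(\lambda'n_*^{(\gamma-1)/2},s_0),\qquad V_0=\bar v+b .$$
The energy and momentum densities are $\lambda\mu$ and $\lambda j$, where
$$\mu=n_*\Big(\frac{\hat\rho+\hat p}{1-\psi^4|V_0|^2}-\hat p\Big),\qquad j=n_*\frac{(\hat\rho+\hat p)\,\psi^4V_0}{1-\psi^4|V_0|^2}.$$
The constraints read
$$\partial^jK_{ij}=\lambda\psi^6j_i,\qquad-8\Delta\psi=|K|^2\psi^{-7}+2\lambda\mu\psi^5 .$$

Solve the first equation with the fundamental solution of the flat conformal vector Laplacian. Then $K$ is the convolution of $\lambda\psi^6j$ with a kernel that is smooth away from $0$ and homogeneous of degree $-2$. It remains to solve
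$$\psi=1+\frac1{32\pi|x|}*\big(|K|^2\psi^{-7}+2\lambda\mu\psi^5\big),\qquad\int\psi^6j\,dx=0,$$
where the second equation is imposed to improve the decay of $K$.

This is a $C^1$ system for $(\psi,b)\in C_b(\mathbb R^3)\times\mathbb R^3$. At $\lambda=\lambda'=0$ it has the solution $(1,0)$. The linearization there is triangular. Its diagonal blocks are the identity and the positive definite matrix
$$\int n_*\Big(\frac{\mathrm{Id}}{1-|\bar v|^2}+\frac{2\,\bar v\otimes\bar v}{(1-|\bar v|^2)^2}\Big)dx .$$
The implicit function theorem gives a solution for small $(\lambda,\lambda')$. Set $\lambda'=\lambda^{(\gamma-1)/2}$, so that (3) holds.

By elliptic regularity, $\psi-1$ and $K$ are smooth, and they are $O(\lambda)$ locally in every $C^k$. The source of $K$ has compact support and mean zero, so $K=O(\lambda r^{-3})$. It follows that $\psi=1+M/(4r)+O(\lambda r^{-2})$ with $M=O(\lambda)$. Both expansions may be differentiated.

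Thus $\mathcal N_k=O(\lambda)$ for every $k$. The norms of $n_0$, $w_0$ and $V_0-\bar v$ also tend to zero with $\lambda$. ∎
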